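\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\nn}{\mathbf n}
\newcommand{\nb}{\mathring\nabla}
\newcommand{\Db}{\mathring\Delta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}

\title[Hyperboloidal rigidity without spin]{Rigidity of the hyperboloidal positive mass theorem without a spin assumption}
\author{Claude}
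\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The energy-momentum vector of an isolated system at null infinity should be timelike unless spacetime is flat. We prove this for asymptotically hyperboloidal initial data sets satisfying the dominant energy condition, in all dimensions and without a spin assumption: either $E>|P|$, or the data are a slice of Minkowski spacetime and $(E,P)=0$. This settles the case left open by Hirsch--Jang--Zhang and Hirsch--Khuri--Lesourd--Zhang. The result holds for $C^{2,a}$ data of any decay rate $q>n/2$, and allows several ends and a weakly trapped boundary. The proof obtains a causal Killing field as a Lagrange multiplier and shows that it is null, which forces the manifold to be spin.
\end{abstract}

\maketitle

\section{Introduction}

A positive mass theorem in general relativity has two parts: an inequality for the total energy and momentum, and a description of the initial data for which equality holds. This paper concerns the second part for \emph{asymptotically hyperboloidal} initial data sets $(M^n,g,k)$. In such data both $g$ and $k$ approach the hyperbolic metric at infinity, as they do on a hypersurface which extends to null infinity. The positive mass conjecture states that the dominant energy condition implies $E\ge|P|$, with equality only for slices of Minkowski spacetime.

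For spin manifolds the inequality goes back to \cite{Wang,CH} when $k=g$, and to \cite{CJL,Zhang} in general. Hirsch, Jang and Zhang \cite{HJZ} settled the equality case for spin manifolds under the decay $q>n/2$ which is needed to define the mass.

Without spinors, the inequality for $k=g$ was studied in \cite{ACG,CD,Tsang}, and rigidity for $k=g$ is due to Huang, Jang and Martin \cite{HJM}. For general $k$, Sakovich \cite{Sakovich} treated $n=3$ and Lundberg \cite{Lundberg} treated $n\le7$. Building on Brendle--Wang \cite{BW}, Hirsch, Khuri, Lesourd and Zhang \cite{HKLZ} recently proved $E\ge|P|$ in all dimensions. Their data are $C^{6,a}$, have one end and no boundary, and satisfy a pointwise decay condition on the matter fields. They point out that rigidity remains open when $M$ is not spin and $k\ne g$.

Our main theorem closes this gap, and it does so under the asymptotic hypotheses of \cite{HJZ}.

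\begin{theorem}\label{thm:main}
Let $(M^n,g,k)$, $n\ge3$, be a $C^{2,a}_{-q}$ asymptotically hyperboloidal initial data set with $q>\frac n2$ which satisfies the dominant energy condition. Assume that $\partial M$ is empty or weakly trapped.\footnote{The definitions are given in Section \ref{SS:IDS}.} Then every end satisfies
\[
E\ge|P|.
\]
Equality holds for some end if and only if $\partial M=\emptyset$ and $(M,g)$ embeds isometrically into Minkowski spacetime with second fundamental form $k$. In this case $E=0$ and $P=0$.
\end{theorem}

A complete spacelike hypersurface of Minkowski spacetime is a graph over $\R^n$, because the projection to $\R^n$ does not decrease lengths. Hence black holes and topology force the mass to be positive.

\begin{corollary}
In the setting of Theorem \ref{thm:main}, suppose that $\partial M\ne\emptyset$ or that $M$ is not diffeomorphic to $\R^n$. Then $E>|P|$ for every end.
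\end{corollary}

The proof uses two earlier positive mass theorems, which are stated in Section \ref{SS:inputs}: the inequality from the preprint \cite{HKLZ}, and the spin theorem of \cite{HJZ}. Suppose that $E\le|P|$. A separation argument produces a causal lapse-shift pair $(N,X)$ solving the Killing initial data equations, and duality shows that it is asymptotic to a null translation. The function $\lambda=N^2-|X|^2\ge0$ is a supersolution of a degenerate elliptic equation which diffuses along $X^\perp$. Along horospheres $\lambda$ decays too fast for such a supersolution, so it vanishes. It follows that $X^\perp$ is integrable. Reeb's stability theorem then shows that $M$ is spin and has no boundary, and \cite{HJZ} applies.

Several of these ideas come from earlier work. The use of Lagrange multipliers for the equality case is due to Huang--Lee \cite{HL}, following Bartnik \cite{Bartnik}; see also \cite{HJM}. The closest argument is that of Hirsch--Huang \cite{HH} for asymptotically flat data. They show that the multiplier is causal, derive a degenerate elliptic equation for its length, and conclude that it is null. Lemma \ref{lem:div} is a version of their equation. The doubling of decay rates on horospheres and the use of Reeb's theorem appear in \cite{HJZ}. What is new here is the construction of the multiplier and its asymptotics on a hyperboloidal end at $C^{2,a}$ regularity, the test function of Lemma \ref{lem:slab}, and the treatment of trapped boundaries.

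Section \ref{S:prelim} collects definitions and linear theory. We construct the multiplier in Section \ref{S:mult} and analyze it in Section \ref{S:rigidity}. Section \ref{S:mink} treats slices of Minkowski spacetime and completes the proof of Theorem \ref{thm:main}. Appendix \ref{App} extends the inequality of \cite{HKLZ} to the data that arise in Section \ref{S:mult}.

\section{Definitions and prerequisites}\label{S:prelim}

\subsection{Hyperbolic space}
Let $\HH^n=\{(x,t):t=\sqrt{1+|x|^2}\}\subset\R^{n,1}$, with metric $b$, connection $\nb$ and Laplacian $\Db$. Every $v\in\mathcal N:=\operatorname{span}\{t,x_1,\dots,x_n\}$ satisfies $\nb^2v=vb$. We fix
\[
V=t+x_n .
\]
There are upper half space coordinates $(y,z)\in\R^{n-1}\times(0,\infty)$ in which
\[
b=\frac{|dy|^2+dz^2}{z^2},\qquad V=\frac1z,\qquad t=\frac{1+|y|^2+z^2}{2z}.
\]
We have $|dV|=V$, $|dt|^2=t^2-1$ and $\langle dV,dt\rangle=Vt-1$. Hence, for $\tau>0$,
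\begin{equation}\label{barriers}
\Db t^{-\tau}\le-\tau(n-1-\tau)t^{-\tau},\qquad
\Db(Vt^{-\tau})\le-(\tau-1)(n-\tau)Vt^{-\tau}+2\tau t^{-\tau-1}.
\end{equation}
Let $\mathbb B_x$ be the unit ball centered at $x$. The space $C^{s,a}_{-\tau}$ has the norm $\sup_xt(x)^\tau\|\cdot\|_{C^{s,a}(\mathbb B_x)}$, and we put $\mathcal X_\tau=C^{2,a}_{-\tau}\times C^{1,a}_{-\tau}$.

\subsection{Asymptotically hyperboloidal initial data sets}\label{SS:IDS}
Let $M^n$ be a smooth connected manifold with compact, possibly empty, boundary. Let $g\in C^{2,a}_{\rm loc}$ be a metric and $k\in C^{1,a}_{\rm loc}$ a symmetric $2$-tensor, both regular up to the boundary, where $a\in(0,1)$. Set
\[
\mu=\tfrac12\big(R_g+(\tr k)^2-|k|^2\big),\qquad J=\Div k-d\tr k,\qquad \cR=\Ric+(\tr k)k-k^2 .
\]
The \emph{dominant energy condition} is $\mu\ge|J|$.

\begin{definition}
$(M,g,k)$ is \emph{$C^{2,a}_{-q}$ asymptotically hyperboloidal} if the complement of a compact set is a finite nonempty union of ends, each identified with the exterior of a ball in $\HH^n$, on which
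\[
(e,\eta):=(g-b,\,k-g)\in\mathcal X_q\qquad\text{and}\qquad t(|\mu|+|J|)\in L^1 .
\]
For $q>n/2$ and $v\in\mathcal N$, the energy-momentum functional of an end is
\begin{equation}\label{mass}
\cH(v)=\lim_{r\to\infty}\int_{\{|x|=r\}}\big[v(\Div_be-d\tr_be)+\tr_b(e+2\eta)\,dv-(e+2\eta)(\nb v,\cdot)\big](\nu_b),
\end{equation}
where $\nu_b$ is the outer unit normal. We put $E=\cH(t)$ and $P_i=\cH(x_i)$.
\end{definition}

\begin{definition}
Let $\nn$ be the unit normal of $\partial M$ pointing out of $M$, and let $H=\Div_{\partial M}\nn$. The boundary is \emph{weakly trapped} if each component carries a sign $\epsilon=\pm1$ such that
\[
\vartheta:=H+\epsilon\tr_{\partial M}k\ge0 .
\]
\end{definition}

Equivalently, on each component one of the two null expansions in the direction $-\nn$ is nonpositive. If an end is cut off along a large coordinate sphere, then $\vartheta$ is close to $2(n-1)$ on that sphere, with $\epsilon=1$. So additional ends can be replaced by trapped boundary components.

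Decreasing $q$ is harmless, and from now on we assume
\[
\tfrac n2<q<n-1 .
\]
If $M$ has one end, we extend $t$ to a smooth function $t\ge1$ on $M$, use the spaces $\mathcal X_\tau$ on $M$, and set
\[
\omega=t^{-n-\delta},\qquad\delta=q-\tfrac n2 .
\]
Then $t\omega\in L^1$ and $t^{-2q}=o(\omega)$. We fix a cutoff function $\chi_0$ which is supported in the end and equals $1$ for $t\ge t_1$. We also put $\chi_R=\chi(t/R)$, where $0\le\chi\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

\subsection{Known positive mass theorems}\label{SS:inputs}

\begin{theorem}[{\cite[Theorem 1.1]{HKLZ}}]\label{thm:HKLZ}
Let $(M^n,g,k)$, $n\ge3$, be smooth and asymptotically hyperboloidal, with one end and no boundary. Suppose that $(e,\eta)\in C^{6,a}_{-\tau}\times C^{5,a}_{-\tau}$ and $\mu,J\in C^{4,a}_{-n-\tau_0}$ for some $\tau\in(\frac n2,n)$ and $\tau_0>0$. If $\mu\ge|J|$, then $E\ge|P|$.
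\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1 and Appendix A]{HJZ}}]\label{thm:HJZ}
Let $(M^n,g,k)$, $n\ge3$, be $C^{2,a}_{-q}$ asymptotically hyperboloidal with $q\in(\frac n2,n]$. Suppose that $M$ is spin, $\partial M=\emptyset$ and $\mu\ge|J|$. Then $E\ge|P|$. If $E=|P|$, then $(M,g,k)$ embeds into Minkowski spacetime.
\end{theorem}

In Appendix \ref{App} we deduce the following from Theorem \ref{thm:HKLZ}.

\begin{proposition}\label{prop:strict}
Let $(M,g,k)$ be $C^{2,a}_{-q}$ asymptotically hyperboloidal with one end. If $\mu-|J|\ge c\,\omega$ on $M$ for some $c>0$, and $\vartheta>0$ on $\partial M$, then $E\ge|P|$.
\end{proposition}

\subsection{The linearized constraints on hyperbolic space}
For a pair $\zeta=(h,w)$ of symmetric tensors we write $(g,k)+\zeta=(g+h,\,k+h+w)$, so that $(e,\eta)$ changes by $\zeta$. Let $|\zeta|_{2,1}$ be the sum of the pointwise norms of $h,\nb h,\nb^2h,w,\nb w$. The data $(b,b)+\xi$ with $\xi=(e,\eta)$ satisfy $(\mu,J)=L\xi+O(|\xi|_{2,1}^2)$, where
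\[
L\xi=\Big(\tfrac12\big(\Div_b\Div_be-\Db\tr_be+(n-1)\tr_be\big)+(n-1)\tr_b\eta,\ \ \Div_b\eta-d\tr_b\eta\Big).
\]
For pairs $Y=(N,X)$ and $S=(\sigma,j)$, each consisting of a function and a one-form, let $Y\cdot S=N\sigma+\langle X,j\rangle$. Put $Y_v=(v,-dv)$.

Write $\cH_\xi$ for the expression \eqref{mass}, which is linear in $\xi$. The bracket in \eqref{mass} has divergence $2Y_v\cdot L\xi$. So if $\xi$ is defined on all of $\HH^n$ and $tL\xi\in L^1$, then
\begin{equation}\label{massint}
\cH_\xi(v)=2\int_{\HH^n}Y_v\cdot L\xi .
\end{equation}

\begin{lemma}\label{lem:T}
There is a linear operator $T$, commuting with the isometries of $\HH^n$, such that
\[
LTS=S\qquad\text{and}\qquad\|TS\|_{\mathcal X_\tau}\le C\|S\|_{C^{0,a}_{-\tau}}\qquad\text{for }0<\tau\le n-1 .
\]
If $S$ is smooth outside a compact set and all its derivatives are $O(t^{-\tau})$, then the same holds for $TS$.
\end{lemma}

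\begin{proof}
By \eqref{barriers}, $t^{-\tau}$ is superharmonic. Kato's inequality, the maximum principle on an exhaustion and Schauder estimates show that $c-\Db:C^{2,a}_{-\tau}\to C^{0,a}_{-\tau}$ is an isomorphism on functions and on one-forms, for every $c>0$. Here $\Db$ is the rough Laplacian. Given $S=(\sigma,j)$, solve $\Db Z-(n-1)Z=j$ and put
\[
\pi_{ij}=\nb_iZ_j+\nb_jZ_i-(\Div_bZ)b_{ij}.
\]
Then $\Div_b\pi=j$. Next solve $\frac{n-1}2(n-\Db)\phi=\sigma+\tr_b\pi$. The pair $TS=\big(\phi b,\ \pi-\frac1{n-1}(\tr_b\pi)b\big)$ satisfies $LTS=S$. The last claim follows from interior Schauder estimates.
\end{proof}

\section{A causal Lagrange multiplier}\label{S:mult}

In this section and the next, $(M,g,k)$ satisfies the hypotheses of Theorem \ref{thm:main}, has one end, and has $E\le|P|$. After a rotation of the chart,
\begin{equation}\label{H<0}
\cH(V)=E-|P|\le0 .
\end{equation}

For $\zeta=(h,w)\in\mathcal X_q$ let $(g_s,k_s)=(g,k)+s\zeta$, and let a dot denote the derivative at $s=0$. The one-form $\hat J_s=(1+sg^{-1}h)^{-1/2}J_s$ satisfies $|\hat J_s|_g=|J_s|_{g_s}$. This leads to the modified linearization of Corvino--Huang \cite{CoH},
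\[
\cL\zeta=\big(\dot\mu,\ \dot J-\tfrac12h(J,\cdot)\big).
\]
By Taylor's theorem,
\begin{align}
(\mu_s,\hat J_s)&=(\mu,J)+s\cL\zeta+O(s^2t^{-2q})&&\text{on }M,\label{taylor}\\
\cL\zeta&=L\zeta+O(t^{-q}|\zeta|_{2,1})&&\text{on the end.}\label{LL}
\end{align}
Let $\mathcal Z$ be the space of $\zeta\in\mathcal X_q$ with $L\zeta=O(\omega)$ on the end. For $\zeta\in\mathcal Z$ and small $s$, the data $(g_s,k_s)$ are again $C^{2,a}_{-q}$ asymptotically hyperboloidal.

\begin{proposition}\label{prop:mult}
There exist $Y=(N,X)\in C^2(M)$ and $\ell\ge0$ with the following properties.
\begin{enumerate}
\item $N\ge|X|$ and $N\mu+\langle J,X\rangle=0$ on $M$, and $X=\epsilon N\nn$ on $\partial M$.
\item $Y$ and $\nabla Y$ have no common zero, and $N>0$ in the interior of $M$.
\item Put $B_{ij}=\nabla_iX_j+Nk_{ij}$ and $\cE=dN+k(X,\cdot)$. Then $B$ is antisymmetric, $\Div\cE=0$, and
\begin{equation}\label{KID}
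\nabla_i\nabla_jN=N\big(\Ric+(\tr k)k\big)_{ij}-\nabla_Xk_{ij}-k_{il}B_{jl}-k_{jl}B_{il}+\tfrac12(J_iX_j+J_jX_i).
\end{equation}
\item $\int_MY\cdot\cL\zeta\,dv_g=\frac\ell2\cH_\zeta(V)$ for all $\zeta\in\mathcal Z$ which vanish near $\partial M$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Separation.} Let $\mathcal B$ be the Banach space of continuous pairs $S=(\sigma,j)$ with $\|S\|=\sup|S|/\omega<\infty$. In $\mathcal B\times C^0(\partial M)\times\R$ consider the open convex cone
\[
\mathcal K=\big\{((\sigma,j),\theta,m):\ \inf(\sigma-|j|)/\omega>0,\ \ \theta>0,\ \ m<0\big\}
\]
and the linear subspace
\[
\mathcal W=\big\{\big(\cL\zeta+f(\mu,J),\ \dot\vartheta,\ \cH_\zeta(V)\big):\ \zeta\in\mathcal Z,\ f\in C^0_c(M)\big\}.
\]
Suppose that $(\zeta,f)$ gives a point of $\mathcal K\cap\mathcal W$. By \eqref{taylor},
\[
(\mu_s,\hat J_s)=(1-sf)(\mu,J)+s\big(\cL\zeta+f(\mu,J)\big)+O(s^2\omega).
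\]
So for small $s>0$ the data $(g_s,k_s)$ satisfy the hypotheses of Proposition \ref{prop:strict}. Their functional takes the value $\cH(V)+s\cH_\zeta(V)<0$ on $V$, by \eqref{H<0}. This is a contradiction, so $\mathcal K\cap\mathcal W=\emptyset$.

The Hahn--Banach theorem now gives $\Lambda\in\mathcal B^*$, a measure $\beta\ge0$ on $\partial M$ and a number $\ell\ge0$, not all zero, such that $\Lambda(\sigma,j)\ge0$ whenever $\sigma\ge|j|$, and
\begin{equation}\label{lagrange}
\Lambda\big(\cL\zeta+f(\mu,J)\big)+\int_{\partial M}\dot\vartheta\,d\beta=\frac\ell2\cH_\zeta(V)\qquad\text{for all }\zeta\in\mathcal Z,\ f\in C^0_c(M).
\end{equation}

\emph{Step 2: $\Lambda$ is a measure.} For large $R$ let $S_R=(1-\chi_R)(\omega,0)$ and $\zeta_R=\chi_0TS_R\in\mathcal Z$. As $R\to\infty$ we have $S_R\to0$ in $C^{0,a}_{-q}$, and hence $\zeta_R\to0$ in $\mathcal X_q$. By \eqref{LL}, $\cL\zeta_R-S_R\to0$ in $\mathcal B$. By \eqref{massint}, $\cH_{\zeta_R}(V)$ is positive and tends to $0$. So \eqref{lagrange} gives $\Lambda(S_R)\to0$.

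Positivity of $\Lambda$ gives $|\Lambda((1-\chi_R)S)|\le C\|S\|\Lambda(S_R)$. Thus $\Lambda(S)=\lim\Lambda(\chi_RS)$ for all $S\in\mathcal B$. By the Riesz theorem, $\Lambda$ is integration against a Radon measure $Y=(N,X)$ with $|X|\le N$ and $\int\omega\,dN<\infty$.

\emph{Step 3: The equations.} With $h=\dot g$, the standard variation formulas are
\begin{align*}
\dot\mu&=\tfrac12\big(\Div\Div h-\Delta\tr h-\langle\Ric,h\rangle\big)+\langle k^2-(\tr k)k,h\rangle+\tr k\tr\dot k-\langle k,\dot k\rangle,\\
\dot J_i&=\nabla_j\dot k_{ij}-\nabla_i\tr\dot k-\nabla_j(h_{jl}k_{li})+\tfrac12k_{il}\nabla_l\tr h-\tfrac12k_{jl}\nabla_ih_{jl}+\nabla_i\langle k,h\rangle .
\end{align*}
In \eqref{lagrange}, take first $\dot k$ and then $h$ of the form $\pi-\frac1{n-1}(\tr\pi)g$, where $\pi$ is a test tensor in a coordinate chart. This gives distributional equations
\[
\partial_iX_j+\partial_jX_i=A_1Y,\qquad\partial_i\partial_jN=\partial(A_1Y)+A_0Y,
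\]
where $A_m$ stands for various coefficients which are $C^m$ up to the boundary. Every second derivative of $X$ is a combination of first derivatives of $\partial_iX_j+\partial_jX_i$. Therefore
\begin{equation}\label{finite}
\partial^2Y=\partial(A_1Y)+A_0Y .
\end{equation}
Take the trace of \eqref{finite} and use regularity for the Euclidean Laplacian. In the interior, this gives first $Y\in L^p_{\rm loc}$ for some $p>1$, and then by iteration $Y\in W^{1,p}_{\rm loc}$ for all $p<\infty$. Now \eqref{finite} itself gives $Y\in W^{2,p}_{\rm loc}\subset C^1$, and then $Y\in C^2$.

Equation \eqref{finite} is a linear ODE for $(Y,\partial Y)$ along curves. Hence the interior density of $Y$ with respect to $dv_g$, which we still call $Y$, is $C^2$ up to $\partial M$. It vanishes identically if $Y$ and $\nabla Y$ have a common zero.

Taking $\zeta=0$ in \eqref{lagrange} gives $N\mu+\langle J,X\rangle=0$. Varying $\dot k$ shows that $B$ is antisymmetric. Varying $h$, and substituting $\nabla X=B-Nk$, gives \eqref{KID} with the additional term $(\Div\cE)g_{ij}$ on the right. The trace of that equation is
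\[
(n-1)\Div\cE=-2\big(N\mu+\langle J,X\rangle\big)=0 .
\]
This proves (3).

\emph{Step 4: The boundary.} Let $Y_\partial$ be the part of the measure carried by $\partial M$. For compactly supported variations with $h=0$ on $\partial M$, integration by parts turns \eqref{lagrange} into
\begin{multline*}
\int_{\partial M}\Big(-\tfrac12N\tr_{\partial M}\nabla_\nn h+\dot k(X^\top,\nn)-\langle X,\nn\rangle\tr_{\partial M}\dot k\Big)dA\\
+\int_{\partial M}\Big(\tfrac12\tr_{\partial M}\nabla_\nn h+\epsilon\tr_{\partial M}\dot k\Big)d\beta+Y_\partial(\cL\zeta)=0 .
\end{multline*}
First let $\nabla h$ and $\dot k$ also vanish on $\partial M$. Then $\cL\zeta|_{\partial M}$ still ranges over a dense set of continuous pairs, so $Y_\partial=0$. Varying $\nabla_\nn h$ now gives $\beta=N\,dA$, and varying $\dot k$ gives $X=\epsilon N\nn$. This proves (1) and (4).

If $Y\equiv0$, then $\beta=0$, so $\ell>0$, and \eqref{lagrange} fails for $\zeta_R$. Hence $Y$ and $\nabla Y$ have no common zero. At an interior zero of $N$, the inequality $|X|\le N$ would force $Y$ and $\nabla Y$ to vanish. This proves (2).
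\end{proof}

\section{Rigidity}\label{S:rigidity}

Let $Y=(N,X)$, $B$, $\cE$ and $\ell$ be as in Proposition \ref{prop:mult}, and put
\[
\lambda=N^2-|X|^2\ge0 .
\]

\subsection{Decay of the multiplier}

\begin{lemma}\label{lem:decay}
We have $\ell>0$. After dividing $Y$ by $\ell$,
\[
|\nb^j(Y-Y_V)|\le C(1+V)\,t^{-q}\qquad\text{on the end, for }j=0,1,2 .
\]
\end{lemma}

\begin{proof}
In this proof $X$ is a one-form, and norms refer to $b$. Write $|Y|_1=|Y|+|\nb Y|$. Let $K$ and $\Omega$ be the symmetric and antisymmetric parts of $\nb X+Nb$, and put
\[
\mathcal F(Y)=|\nb^2N-Nb|+|K|+|\nb K| .
\]
Subtracting a multiple of $Y_V$ from $Y$ does not change $\mathcal F$. Since $B$ is antisymmetric, we may replace $k$ by $\eta$ in the two terms of \eqref{KID} that contain $B$. So Proposition \ref{prop:mult}(3) gives
\begin{equation}\label{defect}
\mathcal F(Y)\le Ct^{-q}|Y|_1 .
\end{equation}

\emph{Step 1: Growth bounds.} Put $Z=X+dN$. The Ricci identity on $\HH^n$ gives
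\begin{equation}\label{prolong}
\nb_iZ_j=\Omega_{ij}+O(\mathcal F),\qquad
\nb_i\Omega_{jl}=b_{ij}Z_l-b_{il}Z_j+\nb_jK_{il}-\nb_lK_{ij}.
\end{equation}
Let $U^2=N^2+|dN|^2+|Z|^2+\frac12\sum_{i,j}\Omega_{ij}^2$. Then $U$ is positive and comparable to $|Y|_1$. For a unit vector $\nu$,
\[
U\,\partial_\nu U=2N\,\partial_\nu N+2\Omega(\nu,Z)+O(\mathcal FU).
\]
The first two terms together are at most $U^2$ in absolute value. So $|\partial_\nu\log U|\le1+Ct^{-q}$. Integrating along radial geodesics, we obtain
\begin{equation}\label{growth}
C^{-1}t^{-1}\le|Y|_1\le Ct .
\end{equation}

\emph{Step 2: Duality.} Put $Y'=Y-\ell Y_V$. Let $u>0$ be a smooth function on $\HH^n$ with $|d\log u|$ bounded and $\Db u\le-cu$ for some $c>0$. We claim that, on the end,
\begin{equation}\label{claim}
t^{-q}|Y|_1\le Cu\quad\Longrightarrow\quad|Y'|+|\nb Y'|+|\nb^2Y'|\le C'u .
\end{equation}
Take $x$ with $\mathbb B_x\subset\{t\ge t_1\}$, and $S\in C_c^\infty(\mathbb B_x)$ with $\|S\|_{C^{0,a}}\le1$. Move $x$ to the origin by an isometry and apply Lemma \ref{lem:T} with $\tau=n-1$. This gives $|TS|_{2,1}\le Ce^{-(n-1)d(x,\cdot)}$. Now insert $\zeta=\chi_0TS$ into Proposition \ref{prop:mult}(4). By \eqref{massint} and \eqref{LL},
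\[
\Big|\int Y'\cdot S\,dv_b\Big|\le C\int_{\operatorname{supp}\chi_0}e^{-(n-1)d(x,\cdot)}\,t^{-q}|Y|\,dv_b\le C\int_{\HH^n}G(x,\cdot)(-\Db u)\,dv_b\le Cu(x).
\]
The first bound also absorbs the errors from $d\chi_0$ and from replacing $g$ by $b$. Here $G=c_n\int_d^\infty\sinh^{1-n}\ge C^{-1}e^{-(n-1)d}$ is the Green function of $-\Db$. The last inequality holds for every positive superharmonic function.

Let $[Y']_x$ be the supremum of the left side over all such $S$. It is a norm on $C^1(\overline{\mathbb B}_x)$, and $C^2\subset C^1$ is compact. Hence $\|Y'\|_{C^1}\le\varepsilon\|Y'\|_{C^2}+C_\varepsilon[Y']_x$ on $\mathbb B_x$, with $C_\varepsilon$ independent of $x$ by homogeneity. By \eqref{prolong}, $|\nb^2Y'|\le C(\mathcal F(Y)+|Y'|_1)$. Therefore
\[
\|Y'\|_{C^2(\mathbb B_x)}\le C\Big(\sup_{\mathbb B_x}\mathcal F(Y)+[Y']_x\Big)\le Cu(x),
\]
which proves \eqref{claim}.

\emph{Step 3: Iteration.} By \eqref{barriers} and \eqref{growth} we may take $u=t^{1-q}$ in \eqref{claim}. This gives $|Y|_1\le C(1+V)$. Since $1<q<n-1$, \eqref{barriers} shows that $u=(C_1+V)t^{-q}$ is admissible for large $C_1$. So \eqref{claim} gives the stated bound for $Y-\ell Y_V$.

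If $\ell=0$, then $|Y|_1=O(t^{-q})$ along the ray $\{y=0,\ z\to\infty\}$. This contradicts \eqref{growth}.
\end{proof}

\subsection{An equation for the Lorentzian length}
In the interior of $M$, define the positive semidefinite endomorphism
\[
A=N\operatorname{Id}-N^{-1}X\otimes X .
\]
We write $|B|^2=\sum_{i,j}B_{ij}^2$ and $\cE\wedge X=\cE\otimes X-X\otimes\cE$. The next identity is a divergence form of an equation of Hirsch--Huang \cite[Section 2]{HH}. We derive it directly from the initial data.

\begin{lemma}\label{lem:div}
In the interior of $M$,
\begin{equation}\label{diveq}
\Div(A\nabla\lambda-4\lambda\cE)=-4Q,\qquad
Q=\frac1{2N}|NB-\cE\wedge X|^2+\frac1N\big(\lambda|\cE|^2+\langle\cE,X\rangle^2\big)\ge0 .
\end{equation}
The field $A\nabla\lambda-4\lambda\cE$ is $C^1$ up to $\partial M$, and its normal component vanishes there.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{dlambda}
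\tfrac12d\lambda=N\cE-B(\cdot,X).
\end{equation}
Hence
\[
W:=\tfrac12A\nabla\lambda=N^2\cE-NB(\cdot,X)-\langle\cE,X\rangle X .
\]
This is $C^1$ up to the boundary. There $X=\epsilon N\nn$, so $\lambda=0$ and $\langle W,\nn\rangle=0$.

Write $kX=k(X,\cdot)$. The Ricci identity applied to $B_{ij}=-\nabla_jX_i-Nk_{ij}$, and equation \eqref{KID}, give respectively
\begin{align*}
\nabla_iB_{ij}&=(\tr k)\cE_j-k_{jl}\cE_l-\cR_{jl}X_l-NJ_j,\\
X_iX_j\nabla_i\cE_j&=N\cR(X,X)-B(X,kX)+|X|^2\langle J,X\rangle .
\end{align*}
Using also $dN=\cE-kX$, $\nabla X=B-Nk$ and $\Div\cE=0$, we find
\begin{align*}
\Div(N^2\cE)&=2N|\cE|^2-2Nk(\cE,X),\\
\Div(NB(\cdot,X))&=B(\cE-kX,X)+N|B|^2\\
&\quad+N\big(\tr k\,\langle\cE,X\rangle-k(\cE,X)-\cR(X,X)-N\langle J,X\rangle\big),\\
\Div(\langle\cE,X\rangle X)&=N\cR(X,X)-B(X,kX)+|X|^2\langle J,X\rangle\\
&\quad+B(X,\cE)-Nk(\cE,X)-N\tr k\,\langle\cE,X\rangle .
\end{align*}
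Therefore $\Div W=2N|\cE|^2-N|B|^2+\lambda\langle J,X\rangle$. The last term vanishes. Indeed, $N\mu=-\langle J,X\rangle\le\mu|X|$ shows that at each point $\lambda=0$ or $\mu=|J|=0$.

By \eqref{dlambda}, $\Div(\lambda\cE)=2N|\cE|^2-2B(\cE,X)$. So the left side of \eqref{diveq} equals
\[
-4\big(N|\cE|^2+\tfrac12N|B|^2-2B(\cE,X)\big).
\]
Expanding the square in $Q$ shows that this is $-4Q$.
\end{proof}

\subsection{Asymptotic analysis along horospheres}

\begin{lemma}\label{lem:slab}
For every $c\in\R$ there is $R$ such that $\lambda=0$ on $\{|\log V-c|\le1,\ t\ge2R\}$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $c$. Put $\mathcal Au=\Div(A\nabla u)+4\langle\cE,\nabla u\rangle$. By \eqref{diveq},
\begin{equation}\label{weak}
\int_M\lambda\,\mathcal Au\le0\qquad\text{for all smooth $u\ge0$ with compact support in the end.}
\end{equation}
On $\HH^n$ the model tensor $A_0=V\operatorname{Id}-V^{-1}dV\otimes dV$ satisfies
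\[
A_0\nb V=0,\qquad\Div_b(A_0\nb t)=n-1,\qquad0\le A_0(dt,dt)=2t-V-V^{-1}\le2t .
\]
On the slab $\{|\log V-c|\le2\}$, Lemma \ref{lem:decay} shows that $\lambda$, $\cE$, $A-A_0$ and $\nb(A-A_0)$ are $O(t^{-q})$. So there
\[
\mathcal Au=\Div_b(A_0\nb u)+O(t^{-q})\big(|\nb u|+|\nb^2u|\big).
\]

Define
\[
\psi=1-\tfrac14(\log V-c)^2,\qquad f=t\psi-\sqrt{Rt}.
\]
On $\{f\ge0\}$ we have $1\ge\psi\ge\sqrt{R/t}$, so this set lies in the slab and in $\{t\ge R\}$. On this set,
\[
\mathcal Af\ge(n-1)\Big(\psi-\tfrac12\sqrt{R/t}\Big)-Ct^{1-q}\ge\tfrac{n-1}2\sqrt{R/t}-Ct^{1-q},
\]
with $C$ independent of $R$. Since $q>\frac32$, we can fix $R$ so large that the right side is positive.

Let $\Psi$ be smooth and convex, with $\Psi=0$ on $(-\infty,0]$ and $0<\Psi'\le1$ on $(0,\infty)$. Put $u=\Psi(f)$. Then
\[
\mathcal Au=\Psi'\mathcal Af+\Psi''A(df,df)
\]
is nonnegative everywhere and positive on $\{f>0\}$.

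Now insert $\chi_\rho u$ into \eqref{weak}, with $\rho$ large. We have
\[
\mathcal A(\chi_\rho u)=\chi_\rho\mathcal Au+u\,\mathcal A\chi_\rho+2A(du,d\chi_\rho).
\]
On $\{f\ge0\}$ we have $u\le t$ and $\mathcal At=O(1)$, while $A(dt,dt)$ and $A(df,df)$ are $O(t)$. So the last two terms are bounded independently of $\rho$. They are supported in the part of the slab where $\rho\le t\le2\rho$. This region has volume $O(\rho^{(n-1)/2})$, because $|y|^2\le2zt$. Therefore
\[
\int_M\lambda\,\chi_\rho\,\mathcal Au\le C\rho^{\frac{n-1}2-q}\longrightarrow0\qquad\text{as }\rho\to\infty .
\]
It follows that $\lambda=0$ on $\{f>0\}$. This set contains $\{|\log V-c|\le1,\ t\ge2R\}$.
\end{proof}

To pass from slabs to the whole end, we follow curves tangent to $X^\perp$. By Lemma \ref{lem:decay}, $zX=z^{-1}dz+O((1+z)t^{-q})$, and the error is $O(t^{1-q})$. So for large $t$ the distribution $X^\perp$ is given by
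\begin{equation}\label{slope}
d\log z=\sum_\alpha p_\alpha\,dy_\alpha,\qquad p\in C^2,\qquad|p|\le C\,\frac{1+z}z\,t^{-q}\le C\,\frac{z^{q-1}}{(1+z+|y|)^{2q-1}} .
\end{equation}

\begin{lemma}\label{lem:lift}
There is $t_2$ with the following property. Suppose that $t(y_0,z_0)\ge t_2$, and let $\mathbf e\in\R^{n-1}$ be a unit vector with $\langle y_0,\mathbf e\rangle\ge0$. Then the ray $y_0+s\mathbf e$, $s\ge0$, lifts to a curve tangent to $X^\perp$ which starts at $(y_0,z_0)$ and is defined for all $s\ge0$. Along this curve $|\log(z/z_0)|\le1$ and $t\to\infty$.
\end{lemma}

\begin{proof}
As long as $|\log(z/z_0)|\le1$, we have $t\ge t_2/3$, so \eqref{slope} applies if $t_2$ is large. Moreover $|y|\ge(|y_0|+s)/2$. So the variation of $\log z$ is at most
\[
C\int_0^\infty\frac{z_0^{q-1}\,ds}{(1+z_0+|y_0|+s)^{2q-1}}\le C\,t(y_0,z_0)^{1-q}.
\]
This is less than $1$ for large $t_2$, and the claim follows by continuity.
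\end{proof}

\begin{proposition}\label{prop:null}
We have $N=|X|>0$ on all of $M$, and $X^\perp$ is integrable.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:div}, $\Div(A\nabla\lambda)-4\langle\cE,\nabla\lambda\rangle\le0$. We use Bony's propagation of minima \cite[\S\S2--3]{Bony}, whose two steps are as follows.

Suppose that an open coordinate ball in $\{\lambda>0\}$ touches $\{\lambda=0\}$ at an interior point of $M$, with conormal $\theta$. If $A(\theta,\theta)>0$, then Hopf's barrier gives $d\lambda\ne0$ at that point, which is impossible at a minimum. So $A(\theta,\theta)=0$. Since $|X|\le N$, this means that $\theta$ is proportional to $X$. Next, a closed set is invariant under the flow of any locally Lipschitz vector field which is annihilated by all such conormals \cite[Th\'eor\`eme 2.1]{Bony}. Thus $\{\lambda=0\}$ is invariant under the flow of every $C^1$ vector field orthogonal to $X$.

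The curves of Lemma \ref{lem:lift} are flow lines of such fields. By Lemma \ref{lem:slab}, each of them eventually enters $\{\lambda=0\}$. Hence $\lambda=0$ on $\{t\ge t_2\}$.

Now integrate \eqref{diveq} over $M$. There is no boundary term, so $Q\equiv0$. In the interior this means
\[
NB=\cE\wedge X,\qquad\langle\cE,X\rangle=0,\qquad\lambda\cE=0 .
\]
By \eqref{dlambda}, $\frac12d\lambda=N^{-1}\lambda\cE=0$, so $\lambda\equiv0$. Since $dX$ is a multiple of $B$, we also get $X\wedge dX=0$.

It remains to exclude a zero of $N$ on $\partial M$. At such a point the tangential derivatives of $X$ vanish, because $|X|\le N$ and $N$ has a minimum there. Also $\nabla X=B$ is antisymmetric at that point, so $\nabla X=0$. Then $N=|X|$ gives $dN=0$. This contradicts Proposition \ref{prop:mult}(2).
\end{proof}

\subsection{The topology of $M$}
We use Reeb's global stability theorem in the following form \cite[Theorem 1]{Thurston}. Suppose that a compact connected manifold with nonempty boundary carries a transversely oriented $C^1$ foliation of codimension one, and that its boundary components are leaves. If some leaf $\Sigma$ is compact and simply connected, then the manifold is $\Sigma\times[0,1]$.

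\begin{proposition}\label{prop:top}
$M$ is spin and $\partial M=\emptyset$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:null}, $X^\perp$ defines a transversely oriented $C^2$ foliation of $M$. Since $X=\epsilon N\nn$ on $\partial M$, the boundary components are leaves.

Choose $z_-$ small and $z_+$, $\rho$ large, so that the ball $\{t\le t_2\}\subset\HH^n$ lies in $\{|y|<\rho,\ 3z_-<z<z_+/3\}$. By Lemma \ref{lem:lift} and the Frobenius theorem, the lifts of all rays starting at $(0,z_\pm)$ form a leaf. This leaf is an entire graph $z=\varphi_\pm(y)$ with $|\log(\varphi_\pm/z_\pm)|\le1$.

Let $D\subset M$ be the compact region which contains $\{t\le t_2\}$ and is bounded by these two graphs, the cylinder $\{|y|=\rho\}$ and $\partial M$. The lift of $\partial_{|y|}$ to $X^\perp$ is tangent to the leaves and transverse to the cylinder. Its flow gives a collar of the cylindrical face in which the foliation is a product. Double $D$ along this face, using that collar.

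The double $\hat D$ is compact and connected, and it carries a transversely oriented $C^2$ foliation. Its boundary leaves are two spheres $S^{n-1}$ and two copies of each component of $\partial M$. Since $n\ge3$, Reeb's theorem gives $\hat D\cong S^{n-1}\times[0,1]$. Counting boundary components shows that $\partial M=\emptyset$. Moreover, $\{t\le t_2\}\subset\hat D$ embeds into $\R^n$, so it is spin. It is a deformation retract of $M$, so $M$ is spin.
\end{proof}

\section{Slices of Minkowski spacetime}\label{S:mink}

For the converse we express the mass through curvature, as Herzlich \cite{Herzlich} does for $k=g$.

\begin{lemma}\label{lem:converse}
If an asymptotically hyperboloidal end with $q>n/2$ embeds into Minkowski spacetime with second fundamental form $k$, then $\cH\equiv0$.
\end{lemma}

\begin{proof}
The tensor $\mathcal G=\cR-\mu g$ has trace $-(n-2)\mu$, and
\[
\mathcal G=\Ric-\tfrac12R_gg-\tfrac{(n-1)(n-2)}2g+(n-2)\big(\eta-(\tr\eta)g\big)+O(|\eta|^2).
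\]
Let $\mathcal G'$ be its linearization at $(b,b)$. For smooth $\xi$, the contracted Bianchi identity gives $(-\tr_b\mathcal G'\xi,\ \Div_b\mathcal G'\xi)=(n-2)L\xi$. Hence, for $v\in\mathcal N$,
\[
\int_{\{|x|=r\}}(\mathcal G'\xi)(\nb v,\nu_b)=-(n-2)\int_{\{|x|\le r\}}Y_v\cdot L\xi .
\]
By approximation this also holds for $\xi=\chi_0(e,\eta)$. By \eqref{massint}, the right side then tends to $-\frac{n-2}2\cH(v)$. On a slice of Minkowski spacetime the Gauss equation gives $\mathcal G=0$, so $\mathcal G'\xi=O(t^{-2q})$. The left side is therefore $O(r^{n-2q})$, which tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that some end has $E\le|P|$. Cut off all other ends along large coordinate spheres. The resulting data have one end and weakly trapped boundary. By Proposition \ref{prop:top}, this boundary is empty and the manifold is spin. So $M$ itself has one end, has no boundary, and is spin. Theorem \ref{thm:HJZ} now shows that $E=|P|$ and that $(M,g,k)$ embeds into Minkowski spacetime. Conversely, such an embedding implies $E=0$ and $P=0$ by Lemma \ref{lem:converse}.
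\end{proof}

\appendix
\section{The inequality under strict energy and trapping conditions}\label{App}

Here we prove Proposition \ref{prop:strict}. We first improve the regularity and decay of the data, and then close up the boundary.

\subsection{Density}
The following argument is a linear variant of the density theorems of \cite{EHLS,DS}. The strict energy condition absorbs the nonlinear terms.

\begin{lemma}\label{lem:density}
Let $(g,k)$ be as in Proposition \ref{prop:strict}, and let $\tau=\frac n2+\frac34\delta$. There are smooth data on $M$, with energy-momentum arbitrarily close to $(E,P)$, such that $\mu>|J|$ and $\vartheta>0$. Moreover, $(e,\eta)=O(t^{-\tau})$ and $(\mu,J)=O(\omega)$, together with all their derivatives.
\end{lemma}

\begin{proof}
Note that $\tau<q$ and $t^{-2\tau}=o(\omega)$. Regard $\xi=\chi_0(e,\eta)$ as a pair on $\HH^n$, and put
\[
\xi_R=\chi_R\xi+T\big(\chi_RL\xi-L(\chi_R\xi)+(1-\chi_R)(\omega,0)\big).
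\]
Then
\[
L\xi_R=\chi_RL\xi+(1-\chi_R)(\omega,0).
\]
The argument of $T$ is bounded in $C^{0,a}_{-q}$ and supported in $\{t\ge R\}$. So $\xi_R\to\xi$ in $\mathcal X_\tau$. Since $tL\xi\in L^1$, \eqref{massint} gives $\cH_{\xi_R}\to\cH$.

Let $(g_R,k_R)=(g,k)+\chi_0(\xi_R-\xi)$. On $\{t\ge t_1\}$ we have, uniformly in $R$,
\[
(\mu_R,J_R)=\chi_R(\mu,J)+(1-\chi_R)(\omega,0)+O(t^{-2\tau}).
\]
The norms of $J$ and $J_R$ with respect to $g$, $g_R$ and $b$ differ by $O(t^{-2\tau})$. Hence
\[
\mu_R-|J_R|\ge\min(c,1)\,\omega-Ct^{-2\tau}>0
\]
outside a compact set which is independent of $R$. On that compact set, $\mu_R>|J_R|$ for large $R$ by convergence. The data near $\partial M$ are unchanged.

For $t\ge3R$, Lemma \ref{lem:T} shows that $\xi_R$ is smooth and that all its derivatives are $O(t^{-\tau})$. There $L\xi_R=(\omega,0)$, so all derivatives of $(\mu_R,J_R)$ are $O(\omega)$. Finally, approximate the data on the remaining compact region by smooth data in $C^2\times C^1$. This preserves the strict inequalities.
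\end{proof}

\subsection{Filling in a trapped boundary}
Deformations $k\mapsto k+fg$ are familiar from shielding arguments; see for example \cite{Tsang}. We combine one with a conformal change which cancels the term $|df|$.

\begin{lemma}\label{lem:fill}
Let $(g,k)$ be smooth with $\mu>|J|$. Let $\Sigma$ be a union of components of $\partial M$ on which $\vartheta>0$ with the same sign $\epsilon$. Let $D$ be a compact manifold with $\partial D=\Sigma$. Then $(g,k)$ extends smoothly to $M\cup_\Sigma D$ so that $\mu\ge|J|$.
\end{lemma}

\begin{proof}
Replacing $k$ by $-k$ if necessary, we may assume $\epsilon=1$. Extend $(g,k)$ smoothly to $D$ in any way. Let $s$ be the distance to $\Sigma$ in $D$, and let $\kappa=k(\nabla s,\nabla s)$. Choose $s_0,\theta_0>0$ so that on the collar $\{s\le s_0\}$ the function $s$ is smooth, $\mu\ge|J|$, and
\[
\Delta s+\tr k-\kappa\ge2\theta_0 .
\]
Let $C_0>0$ be a bound for $|k|$ and $|\tr k|$ on $D$, and put $K=C_0^2/(2\theta_0)$.

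For functions $0\le p\le f$ of $s$, set
\[
\phi=-\int_0^sp,\qquad\tilde g=e^{2\phi}g,\qquad\tilde k=e^\phi(k+fg).
\]
Then
\begin{align*}
e^{2\phi}\tilde\mu&=\mu+(n-1)\Big(p'+p\Delta s-\tfrac{n-2}2p^2+f\tr k+\tfrac n2f^2\Big),\\
e^{2\phi}|\tilde J|_{\tilde g}&=\Big|J-(n-1)\big((f'+fp)\,ds+p\,k(\nabla s,\cdot)\big)\Big|_g .
\end{align*}
Suppose that
\begin{equation}\label{mcond}
m:=f'+fp+p\kappa\ge Kp .
\end{equation}
Then $|(f'+fp)\,ds+p\,k(\nabla s,\cdot)|\le(m^2+C_0^2p^2)^{1/2}\le m+\theta_0p$. Put $u=f-p$, and note that $\frac n2f^2-fp-\frac{n-2}2p^2=u(\frac n2f+\frac{n-2}2p)$. On the collar we obtain
\begin{equation}\label{gain}
\frac{e^{2\phi}}{n-1}\big(\tilde\mu-|\tilde J|_{\tilde g}\big)\ge-u'+\theta_0p+u\Big(\frac n2f-C_0\Big).
\end{equation}
We now choose $f$ and $p$ in three stages, depending on a large constant $F$.

On $[0,s_0/2]$ take $p=f$. Let $f$ be smooth and nondecreasing, equal to $e^{-1/s}$ near $0$ and to $F$ near $s_0/2$. Require $f'\ge(K+C_0)f$ wherever $f\le K+C_0$. Then \eqref{mcond} holds, and the right side of \eqref{gain} is $\theta_0p\ge0$.

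On $[s_0/2,s_0]$ take $f=F$. Then \eqref{mcond} holds for $F\ge K+C_0$. For $F\ge2(C_0+\theta_0)$, the right side of \eqref{gain} is at least $-u'+F(\theta_0+u)$. Let $u$ increase smoothly from $0$ to $F$, be constant near both endpoints, and satisfy $(\log(\theta_0+u))'\le F$. This is possible as soon as $Fs_0/2>\log(1+F/\theta_0)$.

On the rest of $D$ take $f=F$ and $p=0$, so that $\phi$ is constant. There
\[
e^{2\phi}\big(\tilde\mu-|\tilde J|_{\tilde g}\big)=\mu-|J|+(n-1)\big(F\tr k+\tfrac n2F^2\big),
\]
which is positive for large $F$. Since $f$ and $\phi$ vanish to infinite order on $\Sigma$, the pair $(\tilde g,\tilde k)$ is the required extension.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strict}]
It suffices to treat the data produced by Lemma \ref{lem:density}. If $\partial M=\emptyset$, apply Theorem \ref{thm:HKLZ}.

Otherwise take a second copy of $M$ and cut off its end along a large sphere, on which $\vartheta>0$. Fill this sphere with a ball, and join each component $\Sigma$ of $\partial M$ to its copy by $\Sigma\times[0,1]$. Lemma \ref{lem:fill} extends the data over each of these pieces. The result is connected, has no boundary, and satisfies the dominant energy condition. Its only end is the end of $M$. Theorem \ref{thm:HKLZ} therefore gives $E\ge|P|$.
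\end{proof}

\end{document}
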